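\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Bir}{\operatorname{Bir}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\cg}{\operatorname{cov.gon}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\kb}{\overline{k}}
\newcommand{\la}{\lambda}
\newcommand{\ra}{\rightarrow}
\newcommand{\dra}{\dashrightarrow}

\title{Pfaffian transformations and birational automorphisms of Severi--Brauer varieties}
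\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

Let $X$ be a Severi--Brauer variety of degree $n$, i.e.\ a form of
$\PP^{n-1}$, over a field $k$ of characteristic zero. The subject of this
paper is the group $\Bir(X)$ of birational automorphisms of $X$ defined over
$k$. We prove that for every $n\ge4$ this group has infinite abelianization,
so that it is neither perfect nor simple (Theorem \ref{all}). If $n\ge5$ is
odd and $X\not\simeq\PP^4$ we prove more: $\Bir(X)$ maps onto a free abelian
group whose rank is the cardinality $|k|$ of $k$, and the kernel contains all
{\it regularizable} elements, that is, those which become biregular on some
birational model of $X$ (Theorem \ref{odd}). In particular, $\Bir(X)$ is not
generated by $\Aut(X)$ and elements of finite order. The same is true for all
$n\ge9$, except possibly when $X$ comes from a division algebra whose degree
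is a power of $2$ (Theorem \ref{most}).

For the projective space itself these are old questions. The simplicity
problem goes back to F.~Enriques. It was solved for the plane by S.~Cantat and
S.~Lamy \cite{CL} and by A.~Lonjou \cite{Lo}, and in higher dimensions by
J.~Blanc, S.~Lamy and S.~Zimmermann \cite{BLZ}, who constructed homomorphisms
to $\Z/2$ using conic bundles. H.-Y.~Lin and E.~Shinder \cite{LS} constructed
homomorphisms to $\Z$ by counting exceptional divisors. In this way they
disproved I.~Cheltsov's conjecture on generation by regularizable elements,
both for projective spaces of dimension at least $4$ over subfields of $\C$
and for suitable products with a projective space. Non-trivial Severi--Brauer
surfaces were studied by J.~Blanc, J.~Schneider and E.~Yasinsky \cite{BSY}.
They showed, among other things, that $\Bir(X)$ is not generated by elements
of finite order if the surface $X$ has a point of degree $6$.

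In higher dimensions these methods need a fibration on some model of $X$. By
a theorem of J.~Koll\'ar \cite{Ko}, $X$ is birational to a product with a
projective space of positive dimension unless it comes from a division algebra
of prime power degree. For such algebras of degree at least $4$ the questions
of simplicity and of generation have, to our knowledge, remained open, and
this is the main case for us. When the degree is prime, no model of $X$ has a
non-trivial fibration into rationally connected varieties (Proposition
\ref{solid}).

Our substitute for a fibration is a closed chain of birational maps between
different Severi--Brauer varieties. Let $X_i$ be the variety of degree $n$
whose Brauer class is $i$ times the class of $X$. For odd $n$ the Pfaffians
of a skew-symmetric $n\times n$ matrix of linear forms in $n$ variables define
a Cremona transformation. Its inverse has a twisted form $X_i\dra X_{-2i}$.
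We claim no novelty for this map: the birationality of these varieties follows
from the results of P.~Roquette \cite{Ro} and S.~Tregub \cite{Tr} on Amitsur's
conjecture, and for $n=5$ the map is the classical quadro-cubic transformation
(see \cite{CK}). Since $-2$ has finite order modulo $n$, the chain
$$X=X_1\dra X_{-2}\dra X_4\dra\ldots$$
returns to $X$. At each step one divisor is extracted and one is contracted.
We show that they are fibered in rational surfaces over two Calabi--Yau
varieties of dimension $n-4$: a linear section of the Grassmannian $\Gr(2,n)$
and the dual section of the Pfaffian variety. These two varieties are not
birational (for $n=5$ this uses the non-triviality of $X$), and the matrices
at different steps can be chosen independently. Hence the invariant of Lin and
Shinder does not vanish on the composition.

For $n=7$ the above pair of varieties is the one found by E.~R{\o}dland
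\cite{Rod}. It was studied by L.~Borisov and A.~C\u{a}ld\u{a}raru \cite{BC}
and used by Borisov \cite{Bo} to show that the affine line is a zero divisor
in the Grothendieck ring. For $n=5$ its untwisted version was studied by
E.~Shinder and Z.~Zhang \cite{SZ}. The idea of looking for such pairs among
the centers of Cremona transformations is due to B.~Hassett and K.-W.~Lai
\cite{HL} and to Lin and Shinder.

For even $n$ the same matrix gives a conic bundle structure on $X$ instead of
a Cremona transformation. In this case we use the homomorphism of \cite{BLZ}
and obtain only quotients of exponent $2$. Thus, simplicity is settled for all
$n\ge4$, while generation by elements of finite order is left open for
division algebras of degree $2^s\ge4$ and for a few other cases with $n\le8$.

\section{Twisted vector spaces}\label{twisted}

Throughout the paper $k$ is a field of characteristic zero with algebraic
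closure $\kb$. Varieties are geometrically integral, and $\PP(V)$ is the space
of lines in $V$. We use the standard facts about Severi--Brauer varieties (see
\cite{GS}). A variety $X$ of degree $n$ is determined by $n$ and by its class
$[X]\in\Br(k)$. This class is killed by $n$, its index divides $n$, and it is
zero if and only if $X$ has a $k$-point.

Choose a finite Galois extension $k'/k$ splitting $X$, and let $\gamma$ be a
$2$-cocycle of $\Gal(k'/k)$ with values in $k'^*$. A {\it twisted vector space
with factor} $\gamma$ is a finite-dimensional $k'$-vector space $V$ with
$\sigma$-semilinear bijections $\rho_\sigma$, $\sigma\in\Gal(k'/k)$, such that
$$\rho_\sigma\rho_{\sigma'}=\gamma(\sigma,\sigma')\rho_{\sigma\sigma'}.$$
The maps $\rho_\sigma$ give a descent datum on $\PP(V)$, hence a
Severi--Brauer variety with class $[\gamma]$. We choose $\gamma$ so that
$[\gamma]=[X]$. Twisted spaces with factor $\gamma^i$ are the same as modules
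over the corresponding crossed product algebra, so they exist in every
dimension divisible by the index of $i[X]$. This index divides $n$. Therefore,
for every $i\in\Z$ there is an $n$-dimensional twisted space $V_i$ with factor
$\gamma^i$. We denote by $X_i$ the resulting form of $\PP(V_i)$. Then
$X_1\simeq X$, and $X_i\simeq X_j$ if $i\equiv j\pmod n$.

Factors are multiplied under tensor products and inverted under duality. It
follows that the space
$$\Hom(V_{-2i},\Lambda^2V_i^*)$$
has trivial factor. By Galois descent it equals $\TT_i\otimes_kk'$, where
$\TT_i$ is the $k$-vector space of maps commuting with all $\rho_\sigma$. The
elements of $\TT_i$ are the parameters of our construction.

The following observation is probably known to experts. It is not used below,
but it shows why the methods based on fibrations do not apply in prime degree.

\begin{prop}\label{solid}
Let $X$ be a non-trivial Severi--Brauer variety of prime degree $\ell$. Then
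there is no dominant rational map $X\dra B$ with $0<\dim B<\dim X$ whose
general geometric fibers are rationally connected.
\end{prop}

\begin{proof}
Let $M$ be a smooth projective geometrically rationally connected variety of
dimension less than $\ell-1$ over a field of characteristic zero. Then
$\chi(\OO_M)=1$, and the denominators of the Todd polynomial in this dimension
are prime to $\ell$. Hence some Chern number of $M$ is prime to $\ell$, and
$M$ has a closed point of degree prime to $\ell$.

Suppose that a map as in the statement exists. We may assume that $B$ is
smooth and projective, and resolve the map by a smooth projective variety
$X'\ra X$. The above remark applies to the generic fiber of $X'\ra B$. So $X$
has a point in an extension of $k(B)$ of degree prime to $\ell$, and $[X]$
vanishes in $\Br(k(B))$. Since $B$ is smooth, $[X]$ vanishes in $\Br(B)$. But
$B$ also has a closed point of degree prime to $\ell$. Restricting to this
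point we get $[X]=0$, a contradiction.
\end{proof}

\section{Pfaffian correspondence}\label{corr}

We work first over $\kb$. Let $V$ and $W$ be vector spaces of dimension
$n\ge4$, and let $T:W\ra\Lambda^2V^*$, $\la\mapsto T_\la$, be a linear map.
Consider the correspondence
$$Z=\{(x,\la)\in\PP(V)\times\PP(W):\ T_\la(x,\cdot)=0\}$$
with projections $p:Z\ra\PP(V)$ and $q:Z\ra\PP(W)$. For $x\in\PP(V)$ we have
the linear map
$$T^x:W\ra(V/x)^*:\la\mapsto T_\la(x,\cdot),$$
defined up to a scalar. The fibers of $p$ and $q$ are the projective spaces
$\PP(\ker T^x)$ and $\PP(\ker T_\la)$. Set
$$S_j=\{x\in\PP(V):\dim\ker T^x=j\},\qquad
Y_j=\{\la\in\PP(W):\dim\ker T_\la=j\}.$$

The scheme $Z$ is the zero locus of a section of the bundle
$\Omega^1(2)\boxtimes\OO(1)$ of rank $n-1$, and the sections obtained from all
$T$ generate this bundle. Moreover, the maps $T\mapsto T^x$ and
$T\mapsto T_\la$ are surjective. Hence, for general $T$ the scheme $Z$ is
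smooth of pure dimension $n-1$, and
\begin{equation}\label{codim}
\operatorname{codim}S_j\ge j(j-1),\qquad
\operatorname{codim}Y_j\ge j(j-1)/2.
\end{equation}

For odd $n=2r+1\ge5$ we associate with $T$ two more varieties. The first is
$$G=\{\Pi\in\Gr(2,V):\ T_\la|_\Pi=0\ \text{for all}\ \la\in W\}.$$
It is the intersection of the Grassmannian with $n$ hyperplanes in the
Pl\"ucker embedding. For general $T$ it is smooth and connected of dimension
$n-4$, and $\omega_G\simeq\OO_G$ by adjunction. It spans the intersection of
these hyperplanes, so
\begin{equation}\label{h0G}
h^0(\OO_G(1))\ge\binom n2-n=\frac{n(n-3)}2.
\end{equation}
If $n\ge7$ then $\Pic(G)$ is generated by $\OO_G(1)$ by the Lefschetz theorem.

The second is the subscheme $Y\subset\PP(W)$ defined by the $n$ principal
Pfaffians of size $n-1$ of $T_\la$. Its support is $Y_3\cup Y_5\cup\ldots$.
For general $T$ it has codimension $3$ and is smooth along $Y_3$. By the
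theorem of D.~Buchsbaum and D.~Eisenbud \cite{BE} it is arithmetically
Gorenstein, with the resolution
$$0\ra\OO(-n)\ra\OO(-r-1)^{n}\ra\OO(-r)^{n}\ra\OO\ra\OO_Y\ra0.$$
In particular, $Y$ is connected and Cohen--Macaulay. By (\ref{codim}) it is
smooth in codimension $1$. Thus, $Y$ is a normal variety of dimension $n-4$,
and the resolution gives
\begin{equation}\label{h0Y}
\omega_Y\simeq\OO_Y,\qquad h^0(\OO_Y(1))=n.
\end{equation}

We fix a non-empty Zariski open set of maps $T$ on which all the above
statements hold, and call its points {\it general}. In the rest of this
section $T$ is general.

\begin{lem}\label{birat}
The variety $Z$ is irreducible and $p$ is birational. If $n$ is odd then $q$
is also birational. If $n$ is even then $q(Z)$ is a rational hypersurface in
$\PP(W)$, the general fiber of $Z\ra q(Z)$ is a line, and this fibration has a
rational section.
\end{lem}

\begin{proof}
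The fibers of $p$ are non-empty projective spaces, since
$\dim W>\dim V/x$. Hence $Z$ is connected, and being smooth it is irreducible.
Since $\dim Z=n-1$, the general fiber of $p$ is a point. If $n$ is odd then
every form $T_\la$ has a kernel, and the same argument applies to $q$.

If $n$ is even then $q(Z)$ is the zero set of the Pfaffian of $T_\la$, which
is a hypersurface by (\ref{codim}). So the general fiber is a line. For a
general hyperplane $H\subset\PP(V)$ the divisor $p^{-1}(H)$ is irreducible and
birational to $H$. It meets a general fiber of $q$ in one point. Thus, it is a
rational section, and $q(Z)$ is birational to $H$.
\end{proof}

For odd $n$ we get a birational map
$$\tau_T=q\circ p^{-1}:\PP(V)\dra\PP(W).$$
Its inverse sends $\la$ to $\ker T_\la$, so it is given by the Pfaffians
defining $Y$. Let us call a dominant rational map $M\dra N$ a {\it ruling} if
the extension $\kb(M)/\kb(N)$ is purely transcendental.

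\begin{lem}\label{exc}
Let $n\ge5$ be odd. Then $p$ has exactly one exceptional prime divisor $E$,
and $q$ has exactly one exceptional prime divisor $F$. There are natural
rulings $E\dra G$ and $F\dra Y$.
\end{lem}

\begin{proof}
By Zariski's main theorem $q$ is an isomorphism outside $q^{-1}(Y)$. The set
$q^{-1}(Y_3)$ is the projectivization of a vector bundle of rank $3$ on $Y_3$,
so it is irreducible of dimension $n-2$. For $j\ge5$ we have
$\dim q^{-1}(Y_j)\le n-7$ by (\ref{codim}). This proves the assertions about
$q$. It follows that $\Pic(Z)$ has rank $2$. Therefore, $p$ also has exactly
one exceptional prime divisor $E$.

By (\ref{codim}) we have $\dim p^{-1}(S_j)\le n-1-(j-1)^2$. Hence the generic
point of $E$ lies over $S_2$, and in particular $S_2$ is non-empty. For
$x\in\PP(V)$ consider the subspace
$$\Pi_x=\{y\in V:\ T_\la(x,y)=0\ \text{for all}\ \la\in W\}.$$
It is the annihilator of the image of $T^x$, so $\dim\Pi_x=\dim\ker T^x$. A
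plane $\Pi$ containing $x$ belongs to $G$ if and only if $\Pi\subset\Pi_x$.
Thus, the map $x\mapsto(\Pi_x,x)$ identifies $S_2$ with an open subset of the
tautological $\PP^1$-bundle over $G$. Finally, $p^{-1}(S_2)$ is the
projectivization of a vector bundle of rank $2$ on $S_2$. So it is irreducible
of dimension $n-2$, its closure is $E$, and $(x,\la)\mapsto\Pi_x$ is the
required ruling.
\end{proof}

Now let $V$ and $W$ be obtained from the twisted spaces $V_i$ and $V_{-2i}$ by
extension of scalars to $\kb$. Since $k$ is infinite, $\TT_i$ contains general
elements. For such an element $T$ all the above constructions commute with the
Galois action. Hence $Z$, $G$, $Y$, $E$, $F$ and the maps between them are
defined over $k$. We write $G_T$, $E_T$, etc., to show the dependence on $T$.
In particular, for odd $n$ we have a birational map over $k$
$$\tau_T:X_i\dra X_{-2i}.$$

\section{The two centers}\label{centers}

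In this section $n\ge5$ is odd. Our goal is to show that the divisors $E$ and
$F$ are not birational over $k$, and that the birational type of $E$ varies
with $T$. The first lemma reduces both questions to $G$ and $Y$. It is a
special case of the uniqueness of the maximal rationally connected fibration.

\begin{lem}\label{cancel}
Let $M\dra N$ and $M'\dra N'$ be rulings defined over $k$. Assume that
$\dim N=\dim N'$ and that $N$ is smooth and projective with geometrically
trivial canonical bundle. If $M$ and $M'$ are birational over $k$, then so are
$N$ and $N'$.
\end{lem}

\begin{proof}
Identify $k(M)$ with $k(M')$. Over $\kb$ we get a dominant rational map
$N'\times\PP^s\dra N$. Since $N$ is not uniruled, this map is constant along
$\PP^s$. Hence $\kb(N)\subset\kb(N')$. This extension is algebraic, while
$\kb(N)$ is algebraically closed in $\kb(M)$. So the two fields coincide, and
it remains to take Galois invariants.
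\end{proof}

For $n=7$ the next statement is well known (see \cite{BC}). For $n\ge11$ the
variety $Y$ is singular, and the proof below does not require any analysis of
its singularities.

\begin{prop}\label{big}
If $n\ge7$ and $T$ is general, then $G$ and $Y$ are not birational over $\kb$.
\end{prop}

\begin{proof}
Suppose that there are birational morphisms $f:U\ra G$ and $g:U\ra Y$, where
$U$ is smooth and projective. Let $\alpha$ be a nowhere vanishing form of top
degree on $G$. Then $f^*\alpha$ is regular and, since $G$ is smooth, it
vanishes along every $f$-exceptional divisor. Since $Y$ is normal, $g$ is an
isomorphism over the complement of a subset of codimension at least $2$. Hence
$f^*\alpha$ defines a non-zero global section of $\omega_Y$. By (\ref{h0Y})
this section vanishes nowhere. It follows that the proper transform of a prime
divisor of $Y$ is never $f$-exceptional. In other words, every prime divisor
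of $Y$, viewed as a valuation of the common function field, is also a prime
divisor of $G$.

Let $D\subset Y$ be an integral hyperplane section and let $D'\subset G$ be
the corresponding prime divisor. A rational function which has at most a
simple pole along $D'$ and no other poles on $G$ has at most a simple pole
along $D$ and no other poles on $Y$. Therefore,
$$h^0(\OO_G(D'))\le h^0(\OO_Y(D))=n.$$
On the other hand, $\OO_G(D')\simeq\OO_G(a)$ for some $a\ge1$. By (\ref{h0G})
the left-hand side is at least $n(n-3)/2>n$, a contradiction.
\end{proof}

For $n=5$ both $G$ and $Y$ are smooth curves of genus one, and they become
isomorphic over $\kb$. Here it is the Brauer class which distinguishes them.
For trivial $X$ the first assertion below is proved in \cite{SZ} by a
different method.

\begin{prop}\label{five}
Let $n=5$ and let $T\in\TT_1$ be general. Then $G\simeq\Pic^2(Y)$ over $k$. If
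$X$ is non-trivial and the $j$-invariant of $G$ is different from $0$ and
$1728$, then $G$ and $Y$ are not isomorphic over $k$.
\end{prop}

\begin{proof}
By (\ref{h0Y}), over $\kb$ the curve $Y\subset\PP(W)$ is embedded by a
complete linear system of degree $5$. Every effective divisor of degree at
most $4$ on $Y$ imposes independent conditions on linear forms. Hence the
chords spanned by two distinct divisors of degree $2$ can meet only on $Y$.
It follows that the secant threefold of $Y$ is birational to the tautological
$\PP^1$-bundle over the symmetric square $S^2Y$. Composing with
$S^2Y\ra\Pic^2(Y)$ we get a ruling of this threefold over $\Pic^2(Y)$, which
is defined over $k$.

The map $\tau_T^{-1}$ is given by quadrics containing $Y$, so it contracts
every chord. Therefore, the proper transform of the secant threefold in $Z$ is
$p$-exceptional, i.e.\ it equals $E$. Applying Lemma \ref{cancel} to the two
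rulings of $E$ we obtain $G\simeq\Pic^2(Y)$.

Let $A$ be the Jacobian of $Y$ and let $\xi\in H^1(k,A)$ be the class of $Y$.
The class of $\Pic^d(Y)$ is $d\xi$. The isomorphism class of $\OO_Y(1)$ is
Galois invariant, so $5\xi=0$. Suppose that $Y\simeq G$. Since $\pm1$ are the
only automorphisms of $A$, we get $2\xi=\pm\xi$, hence $\xi=0$. Thus, the
curve $Y\subset X_{-2}$ has a $k$-point, and $2[X]=0$. As $5[X]=0$, the
variety $X$ is trivial.
\end{proof}

\begin{lem}\label{vary}
For every variety $N$ over $\kb$ the set of general $T$ such that $G_T$ is
birational to $N$ over $\kb$ is not Zariski dense in $\Hom(W,\Lambda^2V^*)$.
\end{lem}

\begin{proof}
If $G_T$ and $G_{T'}$ are birational then they are isomorphic as polarized
varieties. For $n=5$ this is clear. For $n\ge7$ a birational map between them
is an isomorphism in codimension $1$, because both canonical bundles are
trivial. So it identifies the generators $\OO(1)$ of the Picard groups and
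their spaces of sections, and these bundles are very ample. It follows that
the set in question is constructible. If it is dense, then all $G_T$ with $T$
in a non-empty open set are isomorphic as polarized varieties. Equivalently,
the scheme of polarized isomorphisms dominates the space of pairs $(T,T')$.
This scheme is defined over $\Q$, so we may assume that $\kb=\C$.

Let $M$ be the intersection of $\Gr(2,V)$ with $n-1$ general hyperplanes, and
consider a general Lefschetz pencil of hyperplane sections $G$ of $M$. Almost
all of its members are isomorphic as polarized varieties, so its monodromy
group on $H^{n-4}(G,\Q)$ is finite. Now $n-4$ is odd and less than $\dim M$,
so $H^{n-4}(M,\Q)=0$ by the Lefschetz theorem. Hence $H^{n-4}(G,\Q)$ is
spanned by vanishing cycles. This space is non-zero since
$\omega_G\simeq\OO_G$. By the Picard--Lefschetz formula in odd dimension, the
monodromy group contains a non-trivial transvection. Such an element has
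infinite order, a contradiction.
\end{proof}

\section{Closed chains}\label{chains}

We will use the following invariant introduced in \cite{LS}. Let
$\phi:M\dra N$ be a birational map of $d$-dimensional varieties over $k$. Set
$$c(\phi)=\sum_{D\subset N}[D]-\sum_{D\subset M}[D].$$
Here the first (resp.\ second) sum is over the prime divisors at whose generic
point $\phi^{-1}$ (resp.\ $\phi$) is not a local isomorphism. The sums are
taken in the free abelian group generated by the $k$-birational classes of
integral $k$-schemes of dimension $d-1$. By Lemma 2.2 of \cite{LS} one has
\begin{equation}\label{add}
c(\psi\circ\phi)=c(\psi)+c(\phi).
\end{equation}
In particular, $c$ is a homomorphism on $\Bir(M)$. It vanishes on
regularizable elements by (\ref{add}), and on elements of finite order since
its target has no torsion.

The auxiliary factor $B$ in the next theorem will be needed only in section
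\ref{other}. The main case is that of a point.

\begin{thm}\label{odd}
Let $X$ be a Severi--Brauer variety of odd degree $n\ge5$ over $k$, not
isomorphic to $\PP^4$. Let $B$ be a smooth projective geometrically rational
variety over $k$. Then $c(\Bir(X\times B))$ is a free abelian group of rank
$|k|$. In particular, $\Bir(X\times B)$ is not generated by regularizable
elements, elements of finite order and fewer than $|k|$ other elements.
\end{thm}

\begin{proof}
A subgroup of a free abelian group is free, and $\Bir(X\times B)$ has
cardinality at most $|k|$. Let $\mathcal S$ be the set of birational classes
which occur with a non-zero coefficient in some element of the image of $c$.
Every element involves finitely many classes and $k$ is infinite, so it is
enough to show that $|\mathcal S|\ge|k|$. Suppose that this is not so.

Let $m\ge1$ be such that $(-2)^m\equiv1\pmod n$, and fix an isomorphism
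$X_{(-2)^m}\simeq X$. Given general elements $T_s\in\TT_{(-2)^s}$ for
$0\le s<m$, we can form the composition
$$\phi=(\tau_{T_{m-1}}\circ\ldots\circ\tau_{T_1}\circ\tau_{T_0})
\times\operatorname{id}_B\in\Bir(X\times B).$$
By Lemma \ref{exc} we have $c(p\times\operatorname{id}_B)=-[E\times B]$ and
$c(q\times\operatorname{id}_B)=-[F\times B]$. Hence,
\begin{equation}\label{cphi}
c(\phi)=\sum_{s=0}^{m-1}\left([E_{T_s}\times B]-[F_{T_s}\times B]\right).
\end{equation}
Since $B$ is geometrically rational, the maps $E_T\times B\dra G_T$ and
$F_T\times B\dra Y_T$ are rulings.

Choose general $T_1,\ldots,T_{m-1}$ arbitrarily. We form a collection $\Sigma$
of varieties over $\kb$ as follows. It contains $G_{T_s}$ and $Y_{T_s}$ for
$1\le s<m$. For each class in $\mathcal S$ which can be written as
$[E_T\times B]$ with general $T\in\TT_1$, we pick one such $T$ and add $G_T$
to $\Sigma$. If $n=5$ we also add the elliptic curves with $j=0$ and $j=1728$.
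Then $|\Sigma|<|k|$.

The $k$-points of an affine space cannot be covered by fewer than $|k|$
hypersurfaces defined over $\kb$. Indeed, one can choose the coordinates of a
point one after another so that none of the equations becomes identically
zero, because at each step an equation excludes only finitely many values.
Therefore, by Lemma \ref{vary} there is a general $T_0\in\TT_1$ such that
$G_{T_0}$ is not birational over $\kb$ to any member of $\Sigma$. By
Propositions \ref{big} and \ref{five}, $G_{T_0}$ is not birational to
$Y_{T_0}$ over $k$. Now Lemma \ref{cancel} shows that the class
$[E_{T_0}\times B]$ is different from all the other classes appearing in
(\ref{cphi}). So it has coefficient $1$ in $c(\phi)$ and belongs to
$\mathcal S$. But then, again by Lemma \ref{cancel}, $G_{T_0}$ is birational
to a member of $\Sigma$. This contradiction finishes the proof.
\end{proof}

For example, for $n=5$ the automorphism $\phi$ is a composition of four
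quadro-cubic transformations
$$X_1\dra X_3\dra X_4\dra X_2\dra X_1.$$
Its invariant vanishes over $\kb$, since there $G\simeq Y$ at each step. For
$n\ge7$ the invariant of the map constructed above remains non-zero over
$\kb$.

\section{Conic bundles}\label{conic}

For even $n$ the correspondence $Z$ is a conic bundle, and we replace the
invariant $c$ by the homomorphism of Blanc, Lamy and Zimmermann. The
{\it covering gonality} $\cg(\Gamma)$ of a complex variety $\Gamma$ is the
least gonality of a family of curves covering a dense subset of $\Gamma$. It
is a birational invariant, equal to $1$ for ruled varieties. If $\Gamma$ is
smooth and projective, and its canonical bundle is the product of a globally
generated line bundle and $e\ge1$ very ample ones, then
\begin{equation}\label{gon}
\cg(\Gamma)\ge e+2
\end{equation}
by Theorem 1.10 of \cite{BDELU}.

The following statement is Theorem D of \cite{BLZ} combined with the
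computation for the trivial conic bundle in section 6 of that paper. We have
abelianized the target and retained only the birational class of the marked
hypersurface.

\begin{thm}[\cite{BLZ}]\label{blz}
For every $N\ge3$ there are an integer $d>1$ and a homomorphism
$$\psi:\Bir(\PP^1_\C\times\PP^{N-1}_\C)\ra\bigoplus_{[\Gamma]}\Z/2,$$
where $[\Gamma]$ runs through the birational classes of complex varieties of
dimension $N-2$ with $\cg(\Gamma)>d$, with the following property. For
$g\in\PGL_2(\C(\PP^{N-1}))$ one has
\begin{equation}\label{det}
\psi(g)=\sum_\Gamma\ord_\Gamma(\det g)\,[\Gamma],
\end{equation}
where the sum is over the prime divisors $\Gamma\subset\PP^{N-1}$ with
$\cg(\Gamma)>d$.
\end{thm}

In (\ref{det}) one can replace $\PP^{N-1}$ by any smooth projective variety
birational to it. Indeed, by Abhyankar's lemma a prime divisor of one smooth
projective model which is not a divisor on another one is ruled.

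We need a version of Theorem B of \cite{BLZ} which makes no assumptions on a
model of the conic bundle over $k$.

\begin{prop}\label{cb}
Let $B$ be a geometrically rational variety over $k$ of dimension at least
$2$. Let $M\dra B$ be a dominant rational map whose generic fiber is
birational to a smooth conic $Q$ over $K=k(B)$. Assume that $Q$ has a point
over $\kb(B)$. Then the group $\Bir(M)^{ab}\otimes\Z/2$ is infinite.
\end{prop}

\begin{proof}
We may assume that $B$ is smooth and projective. Let $D$ be the quaternion
algebra over $K$ associated with $Q$, so that
$$D^*/K^*=\Aut(Q)\subset\Bir(M).$$
Using an embedding $Q\subset\PP^2_K$ we may replace $M$ by a subvariety of
$B\times\PP^2$. Intersect it with a general divisor of the class
$H\boxtimes\OO(1)$, where $H$ is very ample on $B$. By Bertini's theorem the
intersection is geometrically integral. Its function field $L$ is a quadratic
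extension of $K$ over which $Q$ has a point. Hence $L$ embeds into $D$, and
the reduced norm of $D$ restricts to the norm $N_{L/K}$.

Let $R$ be a smooth projective model of $L$ with a morphism $f:R\ra B$, and
let $A$ be a very ample divisor on $R$. For every $m\ge1$ choose a general
divisor $\Gamma_m\in|2mA|$ defined over $k$. It is smooth and geometrically
connected. We claim that $f$ maps it birationally onto its image. Indeed, let
$U\subset R$ be the preimage of a dense open subset of $B$ over which $f$ is a
finite \'etale double cover, and let $\iota$ be the covering involution of
$U$. The points $u$ and $\iota(u)$ impose two independent conditions on
$|2mA|$. So for general $\Gamma_m$ the set of $u\in U$ such that both of them
lie on $\Gamma_m$ has codimension at least $2$ in $U$, which proves the claim.

Let $g_m\in L^*$ be a function with divisor $\Gamma_m-2mA$. Then
\begin{equation}\label{norm}
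\dv(N_{L/K}(g_m))=f(\Gamma_m)-2mf_*A.
\end{equation}
By adjunction the canonical class of $\Gamma_m$ is the restriction of
$K_R+2mA$. So the geometric genus of $\Gamma_m$ tends to infinity with $m$.
Choose $a$ such that $K_R+aA$ is globally generated, and let $d$ be as in
Theorem \ref{blz} for $N=\dim M$. Let $I$ be an infinite set of integers $m$
with $2m-a>d$ for which the geometric genera of $\Gamma_m$ are distinct.

We show that the classes of $g_m$, $m\in I$, are linearly independent in
$\Bir(M)^{ab}\otimes\Z/2$. A relation between them expresses a non-empty
product of distinct $g_m$ through finitely many squares and commutators. All
the varieties and maps involved are defined over a finitely generated subfield
$k_0\subset k$. Enlarging $k_0$ we may assume that $B$ is rational over
$\overline{k_0}$ and that $Q$ has a point over $\overline{k_0}(B)$. Embed
$\overline{k_0}$ into $\C$. Then $M_\C$ is birational to $\PP^1\times B_\C$
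over $B_\C$, and $g_m$ becomes an element of $\PGL_2(\C(B))$ with determinant
$N_{L/K}(g_m)$. By (\ref{gon}) we have $\cg(\Gamma_m)>d$. Therefore,
(\ref{det}) and (\ref{norm}) give $\psi(g_m)=[\Gamma_m]$. These are distinct
basis elements, so the relation is impossible.
\end{proof}

\begin{thm}\label{all}
Let $X$ be a Severi--Brauer variety of dimension at least $3$ over a field of
characteristic zero. Then $\Bir(X)$ maps onto an infinite direct sum of copies
of $\Z/2$. In particular, it is neither perfect nor simple.
\end{thm}

\begin{proof}
If the degree $n$ is odd and $X\not\simeq\PP^4$, this follows from Theorem
\ref{odd}. For $\PP^4$ we apply Proposition \ref{cb} to the projection from a
point. If $n$ is even, take a general $T\in\TT_1$. By Lemma \ref{birat} the
variety $Z$ is birational to $X$, the variety $q(Z)\subset X_{-2}$ is
geometrically rational of dimension $n-2\ge2$, and the generic fiber of
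$Z\ra q(Z)$ is a form of $\PP^1$ which has a point over $\kb(q(Z))$. Hence
Proposition \ref{cb} applies again.
\end{proof}

\section{Composite degrees}\label{other}

Theorem \ref{odd} also gives free abelian quotients for most varieties of even
degree. For this we need two birational decompositions. If $X$ has degree $n$
and index $e$, and $X'$ is the variety of degree $e$ with the same class, then
\begin{equation}\label{min}
X\ \text{is birational to}\ X'\times\PP^{n-e}
\end{equation}
(see Lemma 6 of \cite{Ko}). If $X'$ and $X''$ have relatively prime degrees
$a$ and $b$, and $X$ is the variety of degree $ab$ with class $[X']+[X'']$,
then by Theorem 2 of \cite{Ko}
\begin{equation}\label{prod}
X\ \text{is birational to}\ X'\times X''\times\PP^{(a-1)(b-1)}.
\end{equation}
In the cases where a large projective factor appears, the next statement
overlaps with the results of \cite{LS} on products.

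\begin{thm}\label{most}
Let $X$ be a Severi--Brauer variety of degree $n\ge9$ over $k$ which does not
come from a division algebra whose degree is a power of $2$. Then $c(\Bir(X))$
is a free abelian group of rank $|k|$. In particular, $\Bir(X)$ is not
generated by regularizable elements and elements of finite order.
\end{thm}

\begin{proof}
By (\ref{add}) the group $c(\Bir(X))$ depends only on the birational class of
$X$. By Theorem \ref{odd} we may assume that $n$ is even. It is then enough to
show that $X$ is birational to a product of Severi--Brauer varieties one of
which is either $\PP^6$ or non-trivial of odd degree at least $5$.

Suppose first that the index $e$ of $X$ is less than $n$. Then $n-e\ge6$
unless $n=10$ and $e=5$. In the former case (\ref{min}) gives a birational
factor $\PP^6$. In the latter case it gives a non-trivial factor of degree
$5$.

Now let $e=n$. Write $n=ab$, where $a\ge3$ is odd and $b$ is a power of $2$.
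By the primary decomposition of division algebras we can apply (\ref{prod})
with $X'$ non-trivial of degree $a$. If $a\ge5$ we are done. If $a=3$ then
$b\ge4$, so $(a-1)(b-1)\ge6$.
\end{proof}

The excluded division algebras cannot be reached in this way. For even $n$ the
linear section $G$ of the Grassmannian is still present, but $q$ is no longer
birational, so there is no second center to compare it with. We do not know
whether $c$ vanishes on $\Bir(X)$ when $X$ comes from a division algebra of
degree $2^s\ge4$.

\begin{thebibliography}{99}

\bibitem{BDELU} F.~Bastianelli, P.~De Poi, L.~Ein, R.~Lazarsfeld, B.~Ullery,
{\it Measures of irrationality for hypersurfaces of large degree},
Compos. Math. 153 (2017), 2368--2393.

\bibitem{BLZ} J.~Blanc, S.~Lamy, S.~Zimmermann,
{\it Quotients of higher-dimensional Cremona groups},
Acta Math. 226 (2021), 211--318.

\bibitem{BSY} J.~Blanc, J.~Schneider, E.~Yasinsky,
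{\it Birational maps of Severi--Brauer surfaces, with applications to Cremona
groups of higher rank}, arXiv:2211.17123.

\bibitem{Bo} L.~Borisov,
{\it The class of the affine line is a zero divisor in the Grothendieck ring},
J. Algebraic Geom. 27 (2018), 203--209.

\bibitem{BC} L.~Borisov, A.~C\u{a}ld\u{a}raru,
{\it The Pfaffian--Grassmannian derived equivalence},
J. Algebraic Geom. 18 (2009), 201--222.

\bibitem{BE} D.~Buchsbaum, D.~Eisenbud,
{\it Algebra structures for finite free resolutions, and some structure
theorems for ideals of codimension 3}, Amer. J. Math. 99 (1977), 447--485.

\bibitem{CL} S.~Cantat, S.~Lamy,
{\it Normal subgroups in the Cremona group}, Acta Math. 210 (2013), 31--94.

\bibitem{CK} B.~Crauder, S.~Katz,
{\it Cremona transformations with smooth irreducible fundamental locus},
Amer. J. Math. 111 (1989), 289--307.

\bibitem{GS} P.~Gille, T.~Szamuely,
{\it Central simple algebras and Galois cohomology},
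Cambridge University Press, 2006.

\bibitem{HL} B.~Hassett, K.-W.~Lai,
{\it Cremona transformations and derived equivalences of K3 surfaces},
Compos. Math. 154 (2018), 1508--1533.

\bibitem{Ko} J.~Koll\'ar,
{\it Birational equivalence of Severi--Brauer varieties}, arXiv:2505.24720.

\bibitem{LS} H.-Y.~Lin, E.~Shinder,
{\it Motivic invariants of birational maps},
Ann. of Math. 199 (2024), 445--478.

\bibitem{Lo} A.~Lonjou,
{\it Non simplicit\'e du groupe de Cremona sur tout corps},
Ann. Inst. Fourier 66 (2016), 2021--2046.

\bibitem{Rod} E.~A.~R{\o}dland,
{\it The Pfaffian Calabi--Yau, its mirror, and their link to the Grassmannian
$G(2,7)$}, Compositio Math. 122 (2000), 135--149.

\bibitem{Ro} P.~Roquette,
{\it Isomorphisms of generic splitting fields of simple algebras},
J. Reine Angew. Math. 214/215 (1964), 207--226.

\bibitem{SZ} E.~Shinder, Z.~Zhang,
{\it L-equivalence for degree five elliptic curves, elliptic fibrations and K3
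surfaces}, Bull. London Math. Soc. 52 (2020), 395--409.

\bibitem{Tr} S.~L.~Tregub,
{\it On the birational equivalence of Brauer--Severi varieties},
Russian Math. Surveys 46:6 (1991), 229.

\end{thebibliography}

\end{document}
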